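\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\dz}{\partial_z}
\DeclareMathOperator{\grad}{grad}

\title{Magnetoresistance of Random Conductors via Nonreversible Diffusions:\\ A Proof of the Dreizin--Dykhne Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
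\maketitle

\begin{abstract}
Dreizin and Dykhne predicted in 1972 that random fluctuations of the carrier density make the transverse resistivity of a three-dimensional conductor grow like $B^{2/3}$ in a strong magnetic field $B$. We prove this law, with an exact asymptotic constant, for smooth stationary media with a finite range of dependence and arbitrary contrast. The constant depends on the medium only through two mean values and the covariance of the density integrated along the field. If this integrated covariance vanishes, the magnetoresistance stays bounded. The proof treats the Hall effect as a nonreversible perturbation of a degenerate diffusion.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Write points of $\R^3$ as $(x,z)$ with $x\in\R^2$. Consider a conductor with local resistivity $\varrho(x,z)$ and carrier density $n(x,z)$, placed in a magnetic field of strength $B$ along the $z$-axis. In suitable units its conductivity matrix is
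\begin{equation}\label{eq:ohm}
\sigma=\Big(\varrho I-\frac Bn J\Big)^{-1},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\end{equation}
where $J$ acts on the $x$-plane and is extended by zero. If $(\varrho,n)$ is stationary and ergodic, a large sample behaves like a homogeneous one with a deterministic conductivity $\sigma^{\eff}$ and resistivity $\rho^{\eff}=(\sigma^{\eff})^{-1}$. The problem is to determine these matrices as $B\to\infty$.

In a homogeneous conductor the symmetric part of the resistivity does not depend on $B$. Many materials instead show a transverse resistivity which keeps growing, and inhomogeneity is a standard explanation \cite{herring,PL}. Herring \cite{herring} found a correction linear in $B$, to second order in the fluctuations. This expansion breaks down as $B\to\infty$ in a fixed medium. For that regime Dreizin and Dykhne \cite{DD} predicted
\begin{equation}\label{eq:DD}
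\sigma^{\eff}_{11}\asymp B^{-4/3},\qquad \rho^{\eff}_{11}\asymp B^{2/3}.
\end{equation}
See also the review \cite{isichenko}, and \cite{BS} for an effective medium calculation.

The exponent has a heuristic explanation. The diffusion generated by $\operatorname{div}(\sigma\grad)$ has diffusivity of order one along the field. Across the field it has diffusivity of order $B^{-2}$ and a random incompressible drift of order $B^{-1}$. As in the stratified flow of Matheron and de Marsily \cite{MdM}, repeated visits to the same heights give a transverse displacement $B^{-1}t^{3/4}$. This reaches the correlation length at time $B^{4/3}$. If memory is lost at that time, \eqref{eq:DD} follows. The difficulty is that the transverse noise is still negligible at time $B^{4/3}$, so the loss of memory must come from the drift.

\subsection{The Hall Effect as a Nonreversible Perturbation}

Duncan, Leli\`evre and Pavliotis \cite{DLP} studied Langevin samplers with generator $\cS+\alpha\cA$, where $\cS$ is symmetric and $\cA$ is an antisymmetric transport operator. They wrote the asymptotic variance as the Dirichlet form of the solution of a Poisson equation. They then analysed it through the operator
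\begin{equation}\label{eq:G}
\cG=(-\cS)^{-1}\cA ,
\end{equation}
which is skew-adjoint for the Dirichlet inner product. This approach goes back to Golden and Papanicolaou \cite{GP} and Avellaneda and Majda \cite{AM}. The conductivity problem has the same structure, with the Hall term providing $\cA$.

The first-order bounds of this theory place $\sigma^{\eff}_{11}$ between $cB^{-2}$ and $CB^{-1}$. They allow anything from a bounded magnetoresistance to Herring's linear growth. Fannjiang and Papanicolaou developed variational principles which give scaling laws for planar periodic flows \cite{FP94} and, under percolation hypotheses, for planar random flows \cite{FP97}. Nearly stratified flows were studied in \cite{AM92}. For rigorous work on the three-dimensional Hall effect in periodic composites, see \cite{BM,BP}. We know of no earlier proof of either inequality in \eqref{eq:DD}.

\subsection{Objectives of this paper}

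We prove \eqref{eq:DD}, and we show in addition that $B^{-2/3}\rho^{\eff}_{11}$ converges. The limit is expressed through the Dirichlet form of the solution of a Poisson equation whose drift is Gaussian and white in $z$. We also identify the media for which \eqref{eq:DD} fails. The precise statement is Theorem \ref{thm:main}.

In \cite{DLP} the operator $\cG$ is compact. In our limit $\cS=\dz^2$ has no transverse part, $\cG$ is unbounded, and even nonconstant elements of its domain have to be constructed. We obtain them from the following observation. The averages of the drift over several vertical intervals of length $B^{2/3}$ are independent and nearly Gaussian, so they span the transverse plane. The obstruction to inverting $\cS$ can then be removed by solving a linear system at each point $x$. This gives both bounds in \eqref{eq:DD}. It also yields cutoff functions with which we prove that $\cG$ is antisymmetric on all the functions that can arise in the limit. Uniqueness of the limit follows.

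Several ingredients have precedents. Underdetermined linear differential equations are solved algebraically in Gromov \cite[Section 2.3.8]{gromov}. Our Poincar\'e inequality follows the pattern of the kinetic one in \cite{AAMN}. The use of skew-adjointness without a sector condition is familiar from \cite{HTV,KT}; see also \cite{oel}.

Section \ref{sec:poisson} states the result and rescales the Poisson equation. Section \ref{sec:analysis} proves the two-sided bounds and treats the degenerate case. Section \ref{sec:limit} identifies the limit. Section \ref{sec:concl} lists what remains open.

\section{The Effective Conductivity and the Poisson Equation}\label{sec:poisson}

Throughout, $\nabla$ and $\nabla\cdot$ act on $x$ only, and $\grad=(\nabla,\dz)$. The subscript $\perp$ denotes the upper left $2\times2$ block of a matrix.

\begin{ass}\label{ass:medium}
The law of $(\varrho,n)$ is invariant under the translations of $\R^3$, and its restrictions to sets at distance greater than $1$ are independent. The fields are of class $C^3$. For some constant $c_0>0$ we have $\varrho,n\ge c_0$, and both fields and their derivatives of order at most three are bounded by $1/c_0$.
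\end{ass}

We use the following standard facts \cite{JKO}. Let $\sigma$ be a stationary ergodic bounded matrix field with uniformly positive symmetric part. For $P\in\R^3$ there is a random $f\in H^1_{\rm loc}(\R^3)$, unique up to a constant, with stationary square integrable gradient, such that
\begin{equation}\label{eq:cell}
\operatorname{div}(\sigma\grad f)=0,\qquad \E\grad f=P .
\end{equation}
This is the Poisson equation for the corrector $f-P\cdot(x,z)$. The effective matrix satisfies
\begin{equation}\label{eq:eff}
\sigma^{\eff}P=\E[\sigma\grad f],\qquad P\cdot\sigma^{\eff}P=\E[\grad f\cdot\sigma\grad f].
\end{equation}
The map $\sigma\mapsto\sigma^{\eff}$ commutes with transposition and with the addition of a constant antisymmetric matrix.

Put $\bar\varrho=\E\varrho$, $\bar n=\E n$ and
\begin{equation}\label{eq:R}
R(x)=\int_\R \operatorname{Cov}\big(n(x,z),n(0,0)\big)\,dz .
\end{equation}

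\begin{theorem}\label{thm:main}
Let $\sigma$ be given by \eqref{eq:ohm} and suppose that Assumption \ref{ass:medium} holds.
\begin{enumerate}[(a)]
\item If $R\not\equiv0$, there is a symmetric positive definite $2\times2$ matrix $D_R$, depending only on $R$, such that, as $B\to\infty$,
\begin{align}
\sigma^{\eff}_\perp&=\frac{\bar n}{B}J+\bar\varrho^{\,1/3}B^{-4/3}\big(D_R+o(1)\big),\label{eq:mainsigma}\\
\rho^{\eff}_\perp&=-\frac{B}{\bar n}J+\frac{\bar\varrho^{\,1/3}B^{2/3}}{\bar n^{2}}\big(J^\top D_RJ+o(1)\big),\qquad \rho^{\eff}_{33}\to\bar\varrho .\label{eq:mainrho}
\end{align}
The matrix $D_R$ is given by \eqref{eq:D} below, and $D_{tR}=t^{2/3}D_R$ for $t>0$.
\item If $R\equiv0$, then $\rho^{\eff}=-(B/\bar n)J+O(1)$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $n$ is not constant, case (a) holds for all but finitely many directions of the magnetic field. Indeed, the spectral density of $n$ is a nonzero entire function, and $R\equiv0$ for the direction $\nu$ exactly when it vanishes on the plane $\nu^\perp$. The lowest nonzero homogeneous term of its Taylor series is then divisible by $k\cdot\nu$, and a polynomial has finitely many linear factors. In particular, every isotropic medium with nonconstant $n$ falls under (a). Mollified Boolean models of balls are examples.
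\end{remark}

Until the last paragraph of Section \ref{sec:limit} we assume that $\bar\varrho=1$. Except in Section \ref{sec:degenerate}, we also assume that $R\not\equiv0$. Constants $c,C$ may depend on the law of the medium, but not on $B\ge1$.

The matrix $\sigma$ is block diagonal, with $\sigma_{33}=1/\varrho$ and
\[
\sigma_\perp=\frac nBJ+\frac{m}{B^2},\qquad m=\frac{B^2\varrho n^2I-B\varrho^2n^3J}{B^2+\varrho^2n^2}.
\]
All that we use about the stationary field $m$ is that $|m|\le C$ and $p\cdot mp\ge c|p|^2$. Set
\[
\ell=B^{2/3},\qquad \Lambda=\operatorname{diag}(\ell,\ell,1),\qquad \ba(x,z)=\Lambda\Big(\sigma(x,\ell z)-\frac{\bar n}BJ\Big)\Lambda .
\]
Changing variables in \eqref{eq:cell} and \eqref{eq:eff} gives
\begin{equation}\label{eq:scaling}
\ba^{\eff}=\Lambda\Big(\sigma^{\eff}-\frac{\bar n}BJ\Big)\Lambda .
\end{equation}
Define
\begin{equation}\label{eq:W}
W_\ell(x,z)=\ell^{-1/2}\int_0^{\ell z}\big(n(x,s)-\bar n\big)\,ds,\qquad \psi=\dz W_\ell,\qquad U=J\nabla W_\ell,\qquad u=\dz U .
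\end{equation}
Then $\nabla\cdot U=0$, $\ba_\perp=\psi J+\ell^{-1}m$ and $\ba_{33}=1/\varrho$, where $m$ and $\varrho$ are evaluated at $(x,\ell z)$.

Let $f$ solve \eqref{eq:cell} for the matrix $\ba$ and the slope $P=(p,p_3)$. The current $\ba\grad f=(j,q)$ is given by
\[
j=\psi J\nabla f+r,\qquad r=\ell^{-1}m\nabla f,\qquad q=\varrho^{-1}\dz f .
\]
Since $\nabla\cdot(\psi J\nabla f)=-u\cdot\nabla f$, the equation reads
\begin{equation}\label{eq:pde}
\nabla\cdot(uf)=\dz q+\nabla\cdot r .
\end{equation}
The energy density $e=\grad f\cdot\ba\grad f$ satisfies
\begin{equation}\label{eq:energy}
|\dz f|^2+q^2+\ell^{-1}|\nabla f|^2+\ell|r|^2\le Ce,\qquad \cE:=\E e=P\cdot\ba^{\eff}P .
\end{equation}

\section{Analysis of the Effective Conductivity}\label{sec:analysis}

\subsection{Mathematical Setting}

Let $Q=[0,1]^3$, $Q_k=k+Q$ for $k\in\Z^3$, and $\langle\xi\rangle=\E\int_Q\xi$. We shall use repeatedly that $\E[\nabla\cdot T]=0$ whenever $T$ and $\nabla\cdot T$ are integrable and stationary in $x$. To see this, test against a smooth function of $x$ with integral one and take expectations.

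Let $\cX$ be the Polish space of functions $W$ on $\R^3$ such that $W(\cdot,0)=0$ and $W,\nabla W,\nabla^2W$ are continuous, with locally uniform convergence of all three. For $k=(k',k_3)\in\Z^3$, the shift
\[
\tau_kW(x,z)=W(x+k',z+k_3)-W(x+k',k_3)
\]
is a homeomorphism of $\cX$ which preserves the law of $W_\ell$.

\begin{lemma}\label{lem:clt}
As $\ell\to\infty$, $W_\ell$ converges in law in $\cX$ to the centred Gaussian field $W_\infty$ with
\[
\E[W_\infty(x,z)W_\infty(x',z')]=R(x-x')\min(|z|,|z'|)\mathbf 1_{zz'>0}.
\]
Each moment of the supremum of $|W_\ell|+|\nabla W_\ell|+|\nabla^2W_\ell|$ over a compact set is bounded uniformly in $1\le\ell\le\infty$.
\end{lemma}

\begin{proof}
Let $\xi(s)$ be a centred process with range of dependence $1$ and $|\xi|\le A$. For any interval $I$ and any $a<\infty$ we have $\|\int_I\xi\|_{L^a}\le C_aA|I|^{1/2}$. This is trivial if $|I|\le1$. Otherwise cut $I$ into unit intervals, sort them into three independent families and apply Hoeffding's inequality.

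We apply this to $\nabla^i(n-\bar n)(x,\cdot)$, $i\le2$, and to its increments in $x$. On compact sets we obtain
\[
\|\nabla^iW_\ell(x,z)-\nabla^iW_\ell(x',z')\|_{L^a}\le C\big(|x-x'|+|z-z'|^{1/2}\big).
\]
Kolmogorov's criterion gives tightness and the moment bounds. The central limit theorem for finitely dependent sequences identifies the finite-dimensional distributions.
\end{proof}

The field $W_\infty$ has independent increments in $z$, and $R$ has compact support. Hence each of the three coordinate shifts is ergodic for its law. We allow $\ell=\infty$ below, with $\ell^{-1}=0$. In that case $u=\dz U$ is a distribution, and we set $\int_a^b u\,\xi\,dz=[U\xi]_a^b-\int_a^bU\dz\xi\,dz$.

Fix $N=1200$; any sufficiently large even number would do. Choose nonzero functions $\theta_1,\dots,\theta_N\in C_c^\infty((0,1))$ with disjoint supports, and define
\begin{equation}\label{eq:gram}
u_i(x)=\int_0^1\theta_i\,u\,dz,\qquad G=\sum_{i=1}^Nu_i\otimes u_i,\qquad \Gamma=(G+\ell^{-1}I)^{-1},\qquad v_i=\Gamma u_i .
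\end{equation}
Then $\nabla\cdot u_i=0$ and
\begin{equation}\label{eq:span}
\sum_i v_i\otimes u_i=\sum_iu_i\otimes v_i=I-\ell^{-1}\Gamma .
\end{equation}
The size of these fields is controlled by
\[
M=1+\sup_Q\big(|W_\ell|+|\nabla W_\ell|+|\nabla^2W_\ell|\big)+\sup_{[0,1]^2}|\Gamma|,\qquad K_k=M(\tau_kW_\ell)^7 .
\]
On $[0,1]^2$ we have $|u_i|+|\nabla u_i|\le CM$. Since $|\nabla\Gamma|\le C|\Gamma|^2|\nabla G|$, we also have $|v_i|\le CM^2$ and $|\nabla v_i|\le CM^5$ there.

\begin{lemma}\label{lem:span}
There is $\ell_0$ such that $\E K_0^{10}\le C$ for $\ell_0\le\ell\le\infty$. For $\ell=\infty$, almost surely $G(x)$ is invertible for every $x$.
\end{lemma}

\begin{proof}
Let $\ell$ be finite and large, and fix $x$. The vectors $u_i(x)$ are independent, because the supports of the $\theta_i$ are more than $1/\ell$ apart.

For a unit vector $\nu$, the variable $\nu\cdot u_i(x)$ is a sum of $O(\ell)$ centred $2$-dependent terms, each bounded by $C\ell^{-1/2}$. Its variance converges, uniformly in $\nu$, to
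\[
-\|\theta_i\|_{L^2}^2\;J\nu\cdot\nabla^2R(0)J\nu .
\]
This is positive, since the Fourier transform of $R$ is continuous, nonnegative and not identically zero. By \cite[Theorem 2.6]{CS}, a sum of centred $2$-dependent variables $\xi_a$ with total variance one has a distribution function within $C\sum_a\E|\xi_a|^3$ of the standard normal one. Therefore
\begin{equation}\label{eq:anti}
\PP\big(|\nu\cdot u_i(x)|\le s\big)\le C(s+\ell^{-1/2}).
\end{equation}

Let $\ell^{-1}\le t\le1$, and suppose that the operator norm $|\Gamma(x)|$ exceeds $1/t$. Then some unit vector $\nu$ satisfies $|\nu\cdot u_i|\le\sqrt t$ for all $i$. It follows that
\[
|\det(u_{2i-1},u_{2i})|\le\sqrt t\,\big(|u_{2i-1}|+|u_{2i}|\big),\qquad i=1,\dots,N/2 .
\]
So in each pair the shorter vector is within $2\sqrt t$ of the line spanned by the longer one. (For the zero vector we use a fixed line.) Conditioning on one vector and applying \eqref{eq:anti} to the other, we see that this has probability at most $C\sqrt t$. The pairs are independent, so $\PP(|\Gamma(x)|>1/t)\le Ct^{N/4}$. As $|\Gamma|\le\ell$ always, $\E|\Gamma(x)|^{280}\le C$.

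Sobolev's inequality, the Cauchy--Schwarz inequality and Lemma \ref{lem:clt} now give
\[
\E\sup_{[0,1]^2}|\Gamma|^{70}\le C\,\E\big[|\Gamma|^{70}+|\Gamma|^{140}|\nabla G|^{70}\big]\le C .
\]
Thus $\E M^{70}\le C$. The minimum over $[0,1]^2$ of the least eigenvalue of $G$ is continuous on $\cX$. The case $\ell=\infty$ therefore follows from Lemma \ref{lem:clt} and Fatou's lemma.
\end{proof}

\subsection{Expressions for the Transverse Field and Current}

Let $\bar f(x)=\int_0^1f\,dz$ and $\bar e(x)=\int_0^1e\,dz$. The energy bound \eqref{eq:energy} controls $\nabla f$ only up to a factor $\ell^{1/2}$. The next lemma uses the equation to remove this factor, at the cost of one derivative.

\begin{lemma}\label{lem:field}
Let $\ell_0\le\ell<\infty$. There are a vector field $S$ and a matrix field $T$ on $\R^2$, both stationary, such that
\[
\nabla\bar f=S+\nabla\cdot T,\qquad |S|+|T|\le CK_{(k',0)}\,\bar e^{\,1/2}\quad\text{on }k'+[0,1]^2 .
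\]
\end{lemma}

\begin{proof}
Integrate \eqref{eq:pde} against $\theta_i(z)$ and write $f=\bar f+(f-\bar f)$. This gives $u_i\cdot\nabla\bar f=s_i+\nabla\cdot t_i$ in the sense of distributions, where
\[
s_i=-\int_0^1\theta_i'\,q\,dz,\qquad t_i=\int_0^1\Big(\theta_i\,r+U\,\dz\big(\theta_i(f-\bar f)\big)\Big)dz .
\]
Since $|f-\bar f|\le\int_0^1|\dz f|\,dz$ for $0\le z\le1$, we have $|s_i|+|t_i|\le CM\bar e^{1/2}$ on $[0,1]^2$. Multiply by the $C^1$ field $v_i$ and sum over $i$. By \eqref{eq:span}, the identity in the lemma holds with
\[
T=\sum_iv_i\otimes t_i,\qquad S=\sum_i\big(s_iv_i-(t_i\cdot\nabla)v_i\big)+\ell^{-1}\Gamma\nabla\bar f .
\]
The bound follows from those on $v_i$ and from $|\nabla\bar f|\le C\ell^{1/2}\bar e^{1/2}$.
\end{proof}

We next correct a function of $x$ so that its derivative along the drift has almost no vertical average. Let $\ell_0\le\ell\le\infty$, $\eta\in C^2(\R^2)$ and $w(x)=W_\ell(x,1)$. For $0\le z\le1$ set
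\begin{align}
g_\eta(x,z)&=\sum_i\theta_i(z)\,w(x)\,v_i(x)\cdot J\nabla\eta(x),\label{eq:g}\\
h_\eta(x,z)&=\int_0^zu\cdot\nabla(\eta+g_\eta)\,dz'-z\int_0^1u\cdot\nabla(\eta+g_\eta)\,dz' .\label{eq:h}
\end{align}
On the slab $k_3\le z\le k_3+1$ use the same formulas, translated, with $\tau_{(0,k_3)}W_\ell$ in place of $W_\ell$. Both functions vanish at integer heights. Integrating by parts in \eqref{eq:h} and using the bounds on $v_i$, we find
\begin{equation}\label{eq:ghbound}
|g_\eta|+|\dz g_\eta|+|\nabla g_\eta|+|h_\eta|\le CK_k\big(|\nabla\eta|+|\nabla^2\eta|\big)\quad\text{on }Q_k .
\end{equation}
By \eqref{eq:span},
\begin{equation}\label{eq:cancel}
\int_0^1g_\eta\,u\,dz-wJ\nabla\eta=-\ell^{-1}w\,\Gamma J\nabla\eta .
\end{equation}
The divergence of the left side is $\int_0^1u\cdot\nabla(\eta+g_\eta)\,dz$. For $\ell=\infty$ the last term in \eqref{eq:h} therefore vanishes, and $\dz h_\eta=u\cdot\nabla(\eta+g_\eta)$ on all of $\R^3$. Explicitly,
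\begin{equation}\label{eq:domain}
\int U\cdot\dz\big(\xi\,\nabla(\eta+g_\eta)\big)=\int h_\eta\,\dz\xi\qquad(\ell=\infty)
\end{equation}
for every compactly supported $\xi$ with $\xi,\dz\xi\in L^1(\R^3)$.

When $\eta(x)=b\cdot x$ we write $g_b$ and $h_b$. These fields are stationary under $\R^2\times\Z$.

\begin{lemma}\label{lem:current}
For $\ell_0\le\ell<\infty$ and $b\in\R^2$,
\[
\big|\,b\cdot\E j-\langle q\,\dz g_b+h_b\,\dz f\rangle\big|\le C|b|\,\ell^{-1/2}\cE^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $g=g_b$, $h=h_b$ and $Z=gu-\psi Jb$. Test the equation $\nabla\cdot j+\dz q=0$ against $g\mathbf 1_{0\le z\le1}$ times a cutoff in $x$, and take expectations. This gives $\langle q\dz g+j\cdot\nabla g\rangle=0$, so
\[
b\cdot\E j=\langle q\dz g\rangle+\langle r\cdot(b+\nabla g)\rangle+\langle\psi J\nabla f\cdot(b+\nabla g)\rangle .
\]
By \eqref{eq:energy}, \eqref{eq:ghbound} and Lemma \ref{lem:span}, the second term is within the stated error.

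For the third term we use the identity
\[
\psi J\nabla f\cdot(b+\nabla g)=\nabla f\cdot Z+\nabla\cdot(\psi gJ\nabla f).
\]
For fixed finite $\ell$, the fields $\psi,g,Z$ and their $x$-derivatives are bounded. Hence the divergence has mean zero, and the third term equals
\[
\E\Big[\nabla\bar f\cdot\int_0^1Z\,dz\Big]-\big\langle(f-\bar f)\,\nabla\cdot Z\big\rangle .
\]
By \eqref{eq:cancel}, $\int_0^1Z\,dz=-\ell^{-1}w\Gamma Jb$, so the first expectation is also within the stated error. Finally, $\nabla\cdot Z=u\cdot(b+\nabla g)$ differs from $\dz h$ by a function of $x$ alone, and $f-\bar f$ has vertical average zero. Since $h$ vanishes at $z=0$ and $z=1$, we get $-\langle(f-\bar f)\nabla\cdot Z\rangle=\langle h\,\dz f\rangle$.
\end{proof}

\subsection{Quantitative Estimates}

The two lemmas already determine the order of magnitude of the effective conductivity. For a function $\phi$ on $\R^3$, write $[\phi]_k=\int_{Q_k}\phi$.

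\begin{proposition}\label{prop:bounds}
For $\ell_0\le\ell<\infty$ and $P\in\R^3$,
\begin{equation}\label{eq:twosided}
P\cdot\ba^{\eff}P\ge c|P|^2,\qquad |\ba^{\eff}P|\le C|P| .
\end{equation}
Moreover, for every compact $\cK\subset\R^3$,
\begin{equation}\label{eq:poincare}
\E\big\|f-[f]_0\big\|_{L^2(\cK)}^{3/2}\le C_\cK|P|^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:field} gives $p=\E\nabla\bar f=\E S$, so $|p|\le C\cE^{1/2}$ by Lemma \ref{lem:span}. Also $|p_3|=|\E\dz f|\le C\cE^{1/2}$. This proves the lower bound.

Lemma \ref{lem:current} and \eqref{eq:ghbound} give $|\E j|\le C\cE^{1/2}$, and clearly $|\E q|\le C\cE^{1/2}$. Thus $|\ba^{\eff}P|^2\le C\cE\le C|P|\,|\ba^{\eff}P|$, which proves the upper bound.

For \eqref{eq:poincare} we may take $\cK=[-A,A]^3$ with $A$ a positive integer. We have $\|f-\bar f\|_{L^2(\cK)}\le C_A\|\dz f\|_{L^2(\cK)}$. Ne\v cas' inequality \cite[Section IV.1]{BF} states that, on a square, the $L^2$ distance of a function from its mean is at most a constant times the $H^{-1}$ norm of its gradient. Applying it to $\bar f$ and using Lemma \ref{lem:field}, we get
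\[
\|f-[f]_0\|_{L^2(\cK)}\le C_A\max_{Q_k\subset\cK}K_k\;\Big(\int_\cK e\Big)^{1/2}.
\]
H\"older's inequality and Lemma \ref{lem:span} complete the proof, since $\frac1{10}+\frac12<\frac23$.
\end{proof}

\subsection{The Degenerate Case}\label{sec:degenerate}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Here we do not rescale $z$, and the value of $\bar\varrho$ plays no role. Put
\[
\xi=n-\bar n,\qquad \Lambda'=\operatorname{diag}(B,B,1),\qquad \bb=\Lambda'(\sigma^{\eff}-\bar nB^{-1}J)\Lambda' .
\]
Let $f$ solve \eqref{eq:cell} for $\sigma$ with slope $\Lambda'P$. By \eqref{eq:eff} and Jensen's inequality,
\[
P\cdot\bb P\ge c\,\E\big[|\dz f|^2+B^{-2}|\nabla f|^2\big]\ge c|P|^2,\qquad |\bb P|\le|\E[\xi J\nabla f]|+C(P\cdot\bb P)^{1/2}.
\]

Along a vertical line, the covariance of $\xi$, or of a component of $\nabla\xi$, is supported in $[-1,1]$. It has integral zero because $R\equiv0$. Hence $\int_0^z\xi$ and $\Xi(z)=\int_0^zJ\nabla\xi$ are bounded in $L^2(\PP)$ uniformly in $z$. Let $\bar f$ now be the average of $f$ over $0\le z\le L$. Integrating by parts in $x$ and then in $z$ gives
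\[
\E[\xi J\nabla f]=\frac1L\E\Big[J\nabla\bar f\int_0^L\xi\,dz\Big]+\frac1L\E\int_0^L\Big(\Xi(z)-\frac zL\Xi(L)\Big)\dz f\,dz .
\]
Letting $L\to\infty$ with $B$ fixed, we obtain $|\E[\xi J\nabla f]|\le C(P\cdot\bb P)^{1/2}$.

Thus $\bb$ is bounded and $\bb_{33}\ge c$. The off-diagonal blocks of $\sigma^{\eff}$ are therefore $O(B^{-1})$, and the Schur complement of $\sigma^{\eff}_{33}$ is $\bar nB^{-1}J+O(B^{-2})$. Block inversion gives the claim.
\end{proof}

\section{The Gaussian Limit}\label{sec:limit}

\subsection{Antisymmetry of the Limiting Operator}

In this subsection $\ell=\infty$, and all random fields are measurable functions of $W=W_\infty$. For $\phi$ with $\phi,\dz\phi\in L^2_{\rm loc}(\R^3)$, define the distribution $\cA\phi=\nabla\cdot(u\phi)$ by
\begin{equation}\label{eq:A}
(\cA\phi)(\varphi)=\int U\cdot\dz(\phi\nabla\varphi),\qquad\varphi\in C_c^\infty(\R^3).
\end{equation}
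A field $H$ is \emph{stationary} if $H(\cdot+k;W)=H(\cdot;\tau_kW)$ for $k\in\Z^3$. A field $\phi$ is \emph{admissible with slope $P$} if:
\begin{enumerate}[(i)]
\item for each $k\in\Z^3$, the function $\phi(\cdot+k;W)-\phi(\cdot;\tau_kW)$ is almost surely constant in space;
\item $\langle|\dz\phi|^2\rangle<\infty$, and $\E\|\phi-[\phi]_0\|_{L^2(\cK)}^{3/2}<\infty$ for every compact $\cK$;
\item $\E\big([\phi]_k-[\phi]_0\big)=P\cdot k$ for each $k\in\Z^3$.
\end{enumerate}

For $\cS=\dz^2$ the Dirichlet inner product is $\langle\dz\phi\,\dz\phi'\rangle$. If $\cA\phi=\dz H$, then $\dz\cG\phi=-H$ up to a constant. The next result therefore says that $\cG$ is antisymmetric on all admissible functions of slope zero for which it is defined. It is the counterpart of the skew-adjointness lemma in \cite{DLP}.

\begin{proposition}\label{prop:skew}
Let $\phi$ be admissible with slope $0$, and let $H$ be stationary with $\langle H^2\rangle<\infty$. If $\cA\phi=\dz H$ almost surely, then $\langle H\dz\phi\rangle=0$.
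\end{proposition}

\begin{proof}
We may assume that $[\phi]_0=0$.

\emph{Step 1: a chain rule.} We claim that
\begin{equation}\label{eq:chain}
\int U\cdot\dz\big(\tfrac12\phi^2\nabla\varphi\big)=-\int H\,\dz(\phi\varphi),\qquad \varphi\in C_c^\infty(\R^3).
\end{equation}
Let $\cT\xi=\nabla\cdot(U\xi)$, so that $\cA\phi=\dz\cT\phi-\cT\dz\phi$. Write $\xi^\delta$ for the mollification of $\xi$ in $x$ at scale $\delta$. Since $\nabla U$ is locally bounded, Friedrichs' commutator lemma (see \cite[Lemma II.1]{DL}) gives
\[
c_\delta(\xi):=\cT\xi^\delta-(\cT\xi)^\delta\to0\quad\text{in }L^2_{\rm loc},\qquad\text{for }\xi\in L^2_{\rm loc}.
\]
Mollifying the equation, we get
\[
\cA\phi^\delta=\dz\big(H^\delta+c_\delta(\phi)\big)-c_\delta(\dz\phi).
\]
The function $\phi^\delta\varphi$, its $z$-derivative and the $x$-gradients of both are in $L^2$. By density it can be used as a test function. We have
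\[
\phi^\delta\nabla(\phi^\delta\varphi)=\tfrac12(\phi^\delta)^2\nabla\varphi+\nabla\big(\tfrac12(\phi^\delta)^2\varphi\big),
\]
and the last term contributes nothing to \eqref{eq:A} because $\nabla\cdot U=0$. Letting $\delta\to0$ proves \eqref{eq:chain}. By mollification, \eqref{eq:chain} extends to every compactly supported $\varphi$ for which $\varphi,\dz\varphi,\nabla\varphi$ and $\dz\nabla\varphi$ are continuous.

\emph{Step 2: sublinear growth.} Let $L\to\infty$ through the integers. Sums and maxima are over the $k$ with $Q_k\subset[-L,L]^3$, and $\|\cdot\|_s$ is the $s$-norm for the uniform probability measure on these $k$. The symbols $O_\PP$ and $o_\PP$ refer to boundedness and convergence in probability. We claim that
\begin{equation}\label{eq:sublinear}
\sum_kK_k^2\int_{Q_k}\phi^2=o_\PP(L^5).
\end{equation}
Write $\int_{Q_k}\phi^2=F_k^2+\Delta_k^2$, where $F_k=[\phi]_k$ and $\Delta_k=\|\phi-F_k\|_{L^2(Q_k)}$. Lemma \ref{lem:span} gives $\max_k K_k=O_\PP(L^{3/10})$. By (i) and (ii),
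\[
\sum_k\Delta_k^2\le\Big(\sum_k\Delta_k^{3/2}\Big)^{4/3}=O_\PP(L^4).
\]
So the $\Delta_k$ contribute $O_\PP(L^{23/5})$ to \eqref{eq:sublinear}.

The nearest-neighbour increments $dF$ of $F$ are stationary, centred and in $L^{3/2}$. The mean ergodic theorem along the three axes gives $\E|F_k|^{3/2}=o(|k|^{3/2})$, so $\|F\|_{3/2}=o_\PP(L)$. The discrete Sobolev inequality in three dimensions gives
\[
\|F\|_3\le C\big(L\|dF\|_{3/2}+\|F\|_{3/2}\big)=O_\PP(L).
\]
By interpolation $\|F\|_{5/2}=o_\PP(L)$. Hence $\|KF\|_2\le\|K\|_{10}\|F\|_{5/2}=o_\PP(L)$, which proves \eqref{eq:sublinear}.

\emph{Step 3: a corrected cutoff.} Choose $\eta_0\in C_c^\infty((-1,1)^2)$ and $\chi_0\in C_c^\infty((-1,1))$, each with integral one. Put $\eta(x)=\eta_0(x/L)$, $\chi(z)=\chi_0(z/L)$, $g=g_\eta$ and $h=h_\eta$. Apply \eqref{eq:chain} with $\varphi=\chi(\eta+g)$, and evaluate its left side by \eqref{eq:domain} with $\xi=\frac12\chi\phi^2$. This gives
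\[
\int\chi\eta\,H\dz\phi=-\int\Big(\chi gH\dz\phi+H\phi\,\dz\varphi+\chi h\,\phi\,\dz\phi+\tfrac12\chi'h\,\phi^2\Big).
\]
By \eqref{eq:ghbound}, $|g|+|h|+|\dz\varphi|\le CK_k/L$ on $Q_k$. The integrals of $H^2$ and $|\dz\phi|^2$ over $[-L,L]^3$ are $O_\PP(L^3)$. The first term on the right is thus $O_\PP(L^{23/10})$. The other three are $o_\PP(L^3)$, by \eqref{eq:sublinear} and the Cauchy--Schwarz inequality. By the ergodic theorem, the left side divided by $L^3$ converges to $\langle H\dz\phi\rangle$.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $p\in\R^2$, and let $f_p$ be an admissible solution with slope $(p,0)$ of
\begin{equation}\label{eq:limitpde}
\dz^2f_p=\cA f_p .
\end{equation}
Then $\dz f_p$ is uniquely determined by $p$, and
\begin{equation}\label{eq:energyid}
\langle(\dz g_p+h_p)\,\dz f_p\rangle=\langle|\dz f_p|^2\rangle .
\end{equation}
\end{lemma}

\begin{proof}
If $\phi$ is the difference of two such solutions, Proposition \ref{prop:skew} with $H=\dz\phi$ gives $\dz\phi=0$.

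By \eqref{eq:domain} and $\nabla\cdot U=0$, we have $\cA(p\cdot x+g_p)=\dz h_p$. The field $\phi=f_p-p\cdot x-g_p$ is admissible with slope $0$, and $\cA\phi=\dz(\dz f_p-h_p)$. Proposition \ref{prop:skew} yields
\[
\big\langle(\dz f_p-h_p)(\dz f_p-\dz g_p)\big\rangle=0 .
\]
It remains to show that $\langle h_p\dz g_p\rangle=0$. By \eqref{eq:cancel},
\[
\int_0^1h_p\,\dz g_p\,dz=-\int_0^1g_p\,u\cdot(p+\nabla g_p)\,dz=-w\,p\cdot Jp-\frac12\nabla\cdot\int_0^1g_p^2\,u\,dz .
\]
The first term vanishes. The second is the divergence of a stationary field which, together with its divergence, is integrable by Lemma \ref{lem:span}. Its mean is therefore zero.
\end{proof}

\subsection{Convergence of the Effective Conductivity}

\begin{proposition}\label{prop:limit}
For every $p\in\R^2$, equation \eqref{eq:limitpde} has an admissible solution $f_p$ with slope $(p,0)$. As $\ell\to\infty$,
\[
\ba^{\eff}\to\begin{pmatrix}D_R&0\\0&1\end{pmatrix},
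\]
where $D_R$ is the symmetric positive definite matrix given by
\begin{equation}\label{eq:D}
p\cdot D_R\,p=\langle|\dz f_p|^2\rangle .
\end{equation}
\end{proposition}

\begin{proof}
Fix $P=(p,p_3)$ and a sequence $\ell\to\infty$. We now show the dependence on $\ell$ in the notation. By Lemma \ref{lem:clt} and Skorokhod's theorem, we may assume that $W_\ell\to W=W_\infty$ almost surely in $\cX$, on some probability space $\Omega$. Using regular conditional distributions, we enlarge $\Omega$ so that it carries, for each $\ell$, a copy of the medium which produces $W_\ell$. We normalise the corresponding solution by $[f_\ell]_0=0$.

\emph{Step 1: weak limits.} Let $\cK$ be compact. By \eqref{eq:energy} and Proposition \ref{prop:bounds}, $f_\ell$ is bounded in the reflexive space $L^{3/2}(\Omega;L^2(\cK))$. In $L^2(\Omega\times\cK)$, the fields $\dz f_\ell$ and $q_\ell$ are bounded and $r_\ell\to0$. Along a subsequence, $f_\ell$, $\dz f_\ell$ and $q_\ell$ converge weakly in these spaces, for every $\cK$, to $f_\infty$, $\dz f_\infty$ and $q_\infty$.

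For $\varphi\in C_c^\infty(\R^3)$, equation \eqref{eq:pde} reads
\[
\int U_\ell\cdot\dz(f_\ell\nabla\varphi)=-\int\big(q_\ell\,\dz\varphi+r_\ell\cdot\nabla\varphi\big).
\]
By Lemma \ref{lem:clt}, $U_\ell\to U$ in $L^a(\Omega;C(\cK))$ for every $a<\infty$. Multiplying by a bounded random variable, taking expectations and passing to the limit, we obtain $\cA f_\infty=\dz q_\infty$ almost surely.

\emph{Step 2: the vertical current.} We show that $q_\infty=\dz f_\infty$. Put
\[
V(x,z)=\int_0^z\big(\varrho(x,\ell z')-1\big)dz',\qquad Y(x,z)=\int_0^zV\,u_\ell\,dz' .
\]
As in Lemma \ref{lem:clt}, $V$ and $\nabla V$ are $O(\ell^{-1/2})$ in $L^2(\Omega\times\cK)$. Next,
\[
Y(x,z)=\ell^{-3/2}\int_0^{\ell z}\!\!\int_0^s\big(\varrho(x,s')-1\big)J\nabla n(x,s)\,ds'\,ds .
\]
Its second moment is $\ell^{-3}$ times a fourfold integral of the expectation of a product of four bounded centred variables. This expectation vanishes unless each of the four heights is within distance $1$ of another, and such quadruples have volume $O(\ell^2)$. Thus $Y=O(\ell^{-1/2})$ in $L^2(\Omega\times\cK)$. The same argument applies to $\nabla\cdot Y$, whose integrand is $\nabla\varrho(x,s')\cdot J\nabla n(x,s)$.

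Test \eqref{eq:pde} against $V\varphi$. We have $q_\ell\dz V=\dz f_\ell-q_\ell$ and $u_\ell\cdot\nabla(V\varphi)=\varphi\,\dz\nabla\cdot Y+\dz Y\cdot\nabla\varphi$. Therefore
\[
\int(\dz f_\ell-q_\ell)\varphi=-\int\Big(q_\ell V\dz\varphi+r_\ell\cdot\nabla(V\varphi)+(\nabla\cdot Y)\,\dz(f_\ell\varphi)+Y\cdot\dz(f_\ell\nabla\varphi)\Big).
\]
The right side tends to zero in probability, and the left side is bounded in $L^2(\Omega)$. Its weak limit $\int(\dz f_\infty-q_\infty)\varphi$ is therefore zero.

\emph{Step 3: identification.} Let $f=\E[f_\infty\mid W]$. The equation $\cA f_\infty=\dz^2f_\infty$ is linear with $W$-measurable coefficients, so $f$ satisfies it too. Properties (ii) and (iii), with slope $P$, pass to weak limits and to conditional expectations.

To check (i), let $\Phi$ be bounded and continuous on $\cX$, and let $\varphi\in C_c^\infty(\R^3)$ have integral zero. Stationarity of $\grad f_\ell$ gives
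\[
\E\Big[\Phi(\tau_kW_\ell)\int f_\ell(\cdot+k)\varphi\Big]=\E\Big[\Phi(W_\ell)\int f_\ell\,\varphi\Big].
\]
Pass to the limit, and use on the right that $\tau_k$ preserves the law of $W$. We find
\[
\E\Big[\Phi(\tau_kW)\int\big(f(\cdot+k;W)-f(\cdot;\tau_kW)\big)\varphi\Big]=0 .
\]
Since $\tau_k$ is invertible, (i) follows. As $\cA z=0$, the field $f_p=f-p_3z$ is an admissible solution of \eqref{eq:limitpde} with slope $(p,0)$. This proves existence. By Lemma \ref{lem:unique}, $\dz f_p$ does not depend on the subsequence.

\emph{Step 4: the mean current.} Step 2 gives $\E q_\ell\to\langle\dz f_\infty\rangle=p_3$. Since the limiting matrix $G$ is invertible, the fields $\dz g_b$ and $h_b$ built from $W_\ell$ converge almost surely, uniformly on $Q$, to those built from $W$. By \eqref{eq:ghbound} and Lemma \ref{lem:span}, they also converge in $L^2(\Omega\times Q)$. The limits are $W$-measurable, so Lemma \ref{lem:current} gives
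\begin{equation}\label{eq:limitcurrent}
b\cdot\E j_\ell\to\big\langle(\dz g_b+h_b)(p_3+\dz f_p)\big\rangle .
\end{equation}
These limits do not depend on the subsequence. Hence $\ba^{\eff}$ converges to a matrix $\ba_\infty$ which is determined by the law of $W$, that is, by $R$. Its last row is $(0,0,1)$.

The transpose $\ba^\top$ is obtained by replacing $(W_\ell,m)$ with $(-W_\ell,m^\top)$. The whole argument applies to it, and $-W$ has the same law as $W$. So $(\ba^{\eff})^\top$ also converges to $\ba_\infty$. Therefore $\ba_\infty$ is symmetric and has the stated block form. Formula \eqref{eq:D} follows from \eqref{eq:limitcurrent} and \eqref{eq:energyid}. Positivity follows from \eqref{eq:twosided}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $\bar\varrho=1$. Proposition \ref{prop:limit} and \eqref{eq:scaling} give \eqref{eq:mainsigma}. They also show that $\sigma^{\eff}_{33}\to1$ and that the off-diagonal blocks of $\sigma^{\eff}$ are $o(B^{-2/3})$. The Schur complement of $\sigma^{\eff}_{33}$ is thus
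\[
\Sigma=\frac{\bar n}BJ+B^{-4/3}\big(D_R+o(1)\big).
\]
Since $J^{-1}=-J=J^\top$, the Neumann series gives
\[
\rho^{\eff}_\perp=\Sigma^{-1}=-\frac B{\bar n}J+\frac{B^{2/3}}{\bar n^2}\big(J^\top D_RJ+o(1)\big).
\]
Moreover $\rho^{\eff}_{33}=1/\sigma^{\eff}_{33}+o(B^{-4/3})|\Sigma^{-1}|\to1$. This proves \eqref{eq:mainrho}.

Replacing $(n,B)$ with $(sn,sB)$ leaves $\sigma$ unchanged and turns $R$ into $s^2R$. Comparing the two instances of \eqref{eq:mainsigma} gives $D_{s^2R}=s^{4/3}D_R$.

For general $\bar\varrho$, apply the above to the medium $(\varrho/\bar\varrho,\bar\varrho n)$. Its conductivity is $\bar\varrho\sigma$, and its integrated covariance is $\bar\varrho^2R$. The identity $\bar\varrho^{-1}D_{\bar\varrho^2R}=\bar\varrho^{1/3}D_R$ gives the stated formulas.
\end{proof}

\section{Conclusions and Further Work}\label{sec:concl}

For smooth random conductors with a finite range of dependence, the transverse magnetoresistance is either bounded or asymptotic to a positive constant times $B^{2/3}$. If the carrier density is not constant, the second alternative holds for all but finitely many directions of the field. Apart from the factor $\bar\varrho^{1/3}/\bar n^2$, the constant is that of a Gaussian model with the same integrated covariance.

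The following questions are not settled here.
\begin{enumerate}
\item Media with sharp interfaces, including polycrystals. The construction \eqref{eq:g}--\eqref{eq:h} uses two transverse derivatives of the density.
\item Long-range correlations, for which the integral \eqref{eq:R} may diverge.
\item The rate of convergence in Theorem \ref{thm:main}, and the numerical evaluation of $D_R$ from \eqref{eq:D}.
\end{enumerate}

\end{document}
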